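# The mod 2 cohomological invariants of the split spin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the mod 2 cohomological invariants of $n$-dimensional quadratic forms in $I^3$, and of the split group $\mathbf{Spin}_n$, for every $n\ge 3$ and over every field of characteristic not 2. This extends the classifications of Garibaldi for $n\le 12$ and of Rigby for $n=14$, and removes the hypothesis $\sqrt{-1}\in k$ from the latter. The main tool is a chain lemma for split tensor products of quaternion algebras, which reduces the classification to a count in symplectic geometry over $\mathbb F_2$.

## 1. Introduction

The cohomological invariants of $\mathbf O_n$ and $\mathbf O_n^+$ were determined for all $n$ by Serre [GMS]. For spin groups, Rost determined the invariants of degree 3 [GMS] and found invariants of $\mathbf{Spin}_{14}$ in degrees 6 and 7 [Ro]. Garibaldi [Ga] classified the invariants for $n\le12$, in some cases assuming $\sqrt{-1}\in k$. Rigby [Ri], working in characteristic not 2 or 3, removed that assumption for $n=12$ and settled $n=14$ when $\sqrt{-1}\in k$. Garrel [Gr] classified the invariants of Witt classes in $I^3$, with no bound on the dimension.

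The classifications in fixed dimension rest on rational parameterisations of forms in $I^3$, and Merkurjev [Me, Conjecture 4.5] expects these not to exist beyond dimension 14. To our knowledge, no classification was available for any $n\ge15$. We treat all $n$ by finding a substitute for a parameterisation that is valid after an extension of odd degree.

Throughout, $k$ is a field of characteristic not 2. We write
$$H(k)=\bigoplus_i H^i(k,\mathbb Z/2\mathbb Z),\qquad \rho=(-1),\qquad J_1(k)=\{h\in H(k)\mid \rho h=0\}.$$
For even $n$, let $I^3_n(L)$ be the set of isometry classes of $n$-dimensional forms in $I^3(L)$. For odd $n$, let it consist of the $n$-dimensional forms $q$ with $\langle1\rangle\perp q\in I^3(L)$. For $n\ge3$ put $m=\lfloor (n-1)/2\rfloor$ and
$$N(n)=|I_n^3(\mathbb R)|=\begin{cases}\lfloor m/4\rfloor+\lfloor (m+1)/4\rfloor+1& n\text{ odd},\\ 2\lfloor n/8\rfloor+1& n\text{ even}.\end{cases}$$
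The first result combines Theorems 6.4 and 7.2.

**Theorem A.** *If $n\not\equiv0,2\pmod{12}$, then $\operatorname{Inv}(I^3_n)$ is a free $H(k)$-module of rank $N(n)$. If $n\equiv 0,2\pmod{12}$, it is the direct sum of such a module and a copy of $J_1(k)$ with degrees raised by $n/2$.*

*The free module has a homogeneous basis indexed by $0\le i<N(n)$. The $i$-th element has degree $\min(3i,m)$, unless $n$ and $i$ are both even and $3(i-1)\ge m$, in which case it has degree $m+1$.*

The passage to spin groups is made in Theorem 8.4.

**Theorem B.** *$\operatorname{Inv}(\mathbf{Spin}_n)$ is the direct sum of $\operatorname{Inv}(I^3_n)$ and a free $H(k)$-module. This module has one generator, of degree $m+1$, if $n\equiv\pm1\pmod 8$. It has two generators, of degrees $m+1$ and $m+2$, if $n\equiv0\pmod8$. Otherwise it is zero.*

All the generators are explicit. For $\mathbf{Spin}_{14}$ we obtain free generators in degrees $0,3,6$ and a copy of $J_1(k)$ in degree 7, which is Rigby's theorem when $\sqrt{-1}\in k$. Further cases are tabulated in 8.6.

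The geometric input is Theorem 3.3, which can be phrased as follows.

**Theorem C.** *Suppose that $(a_1,b_1)\otimes\dots\otimes(a_m,b_m)$ is split. After a field extension of odd degree, one can make $a_1$ a square by a finite sequence of steps of two kinds: passing to quaternion generators that are monomials in the current ones, and multiplying $b_1$ by a norm from the extension obtained by adjoining $\sqrt{a_1}$.*

The proof uses intersection numbers on a tower of projective bundles, an idea taken from Rost's chain lemma for a single symbol (see [HW]). We compute these numbers with Demazure's operators [De], which were studied in positive characteristic by Kac and Peterson [KP].

Part I proves Theorem C, deduces that invariants are governed by certain functions on isotropic subspaces over $\mathbb F_2$, and counts these functions. In top degree the count is Brouwer's conjecture, proved by Li [Li] and by Blokhuis and Brouwer [BB]. We need it in every degree and prove it independently. Part II contains the classification. Our generators are built from Garrel's divided powers and Becher's Pfister forms, and the last step uses the residue map of a fibration as in [Ri].

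## 2. Preliminaries

**2.1. Cohomological invariants.** For a functor $\mathcal G$ on field extensions of $k$, we write $\operatorname{Inv}(\mathcal G)$ for the $H(k)$-module of natural transformations $\mathcal G\to H$. We abbreviate $(t_S)=\prod_{i\in S}(t_i)$, and recall that $(t)(t)=\rho\,(t)$. We use three standard facts; see [GMS, Part 1, §§9, 16] and [Ga, §2].

(a) Restriction to an extension of odd degree is injective on $H$.

(b) An invariant of $\boldsymbol\mu_2$ or $\boldsymbol\mu_4$ over a field $F$ is uniquely of the form $t\mapsto c_0+(t)c_1$ with $c_i\in H(F)$. Hence an invariant of $H^1(*,\boldsymbol\mu_2)^d\times\mathcal G$ is uniquely a sum $\sum_S(t_S)\alpha_S$ with $\alpha_S\in\operatorname{Inv}(\mathcal G)$.

(c) A class in $H(F(x))$ with zero residue at every closed point of $\mathbb A^1_F$ comes from $H(F)$.

**2.2. Quadratic forms.** We write $\langle\!\langle a\rangle\!\rangle=\langle1,-a\rangle$, and $e_d:I^d\to H^d$ for the usual invariants. We use the following theorems.

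*Garrel* [Gr, §2]. There are invariants $\gamma_i:I^3\to H^{3i}$ such that the series $\gamma(q)=\sum_i\gamma_i(q)X^i$ satisfies $\gamma(q+q')=\gamma(q)\gamma(q')$, and $\gamma(\phi)=1+e_3(\phi)X$ for every 3-Pfister form $\phi$.

*Becher* [Be]. If a tensor product of $m$ quaternion algebras with involutions of the first kind is split and its involution is orthogonal, then that involution is adjoint to an $m$-Pfister form. This form is unique, because similar Pfister forms are isometric.

The next lemma is a variant of an argument of Rost [Ga, §10].

**2.3. Lemma.** *Let $c\in F^\times$, and let $\beta$ be an invariant over $F$ of the functor $L\mapsto\{t\in L^\times/L^{\times2}\mid (c)(t)=0\}$. If $\beta$ vanishes over every field in which $c$ is a square, then $\beta(t)=\beta(1)$ for all $t\in F^\times$ with $(c)(t)=0$.*

*Proof.* By 2.1(a) we may assume that $F$ is perfect. We may also assume that $K=F(\sqrt c)$ is a field and $t=N_{K/F}(\zeta)$ with $\zeta\notin F$. The polynomial $f(x)=N_{K/F}(1+x(\zeta-1))$ is irreducible with splitting field $K$.

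Consider $\beta(f)\in H(F(x))$. The completion of $F(x)$ at a closed point $P$ of $\mathbb A^1$ is $F$-isomorphic to $F(P)((\pi))$. If $f(P)=0$, then $\beta(f)$ vanishes there by hypothesis. Otherwise $f$ has the same square class there as $f(P)$, so $\beta(f)$ becomes the image of $\beta(f(P))\in H(F(P))$. Thus all residues vanish and $\beta(f)$ is constant. Now compare $P=0$ with $P=1$. ∎

**2.4. Lemma.** *Let $\alpha$ be an invariant of tuples $(a_1,\dots,a_n)$ of square classes with $\langle a_1,\dots,a_n\rangle\in I^3_n$. Then $\alpha$ depends only on the isometry class of the form if and only if, whenever $i\neq j$ and $a_i=-a_j$, it is unchanged on multiplying $a_i$ and $a_j$ by a common scalar.*

*Proof.* Necessity is clear. Conversely, apply Lemma 2.3 with $c=-a_ia_j$ to
$$\beta(t)=\alpha(\dots,ta_i,\dots,ta_j,\dots)+\alpha(a_1,\dots,a_n).$$
This shows that $\alpha$ is unchanged when $\langle a_i,a_j\rangle$ is rediagonalised. Witt's chain equivalence theorem [La, I.5.2] completes the proof. ∎

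# Part I: Quaternion decompositions and their invariants

## 3. A chain lemma

In this part, $V$ is an $\mathbb F_2$-space of dimension $2m$ with a nondegenerate alternating form $v\cdot w$. The transvections $\tau_v(w)=w+(v\cdot w)v$ generate $\operatorname{Sp}(V)$.

**3.1. Frames and moves.** A *frame* of an $L$-algebra $A$ is a decomposition $A=\bigoplus_{v\in V}Lx_v$, where the $x_v$ are units satisfying
$$x_vx_w\in Lx_{v+w},\qquad x_vx_w=(-1)^{v\cdot w}x_wx_v.$$
The square classes $a(v)=x_v^2$ then satisfy $a(v+w)=(-1)^{v\cdot w}a(v)a(w)$. Conversely, every such function $a:V\to L^\times/L^{\times2}$ comes from a framed algebra $A(a)$, unique up to isomorphism. For any symplectic basis $(v_i,w_i)$ we have $A(a)=\bigotimes_i(a(v_i),a(w_i))$. Let $\mathcal X_V(L)$ be the set of those $a$ for which $A(a)$ is split.

Write $a\,t^v$ for the function $w\mapsto a(w)t^{v\cdot w}$. If $(a(v))(t)=0$, we call the passage from $a$ to $a\,t^v$ a *move*.

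A move can be carried out inside $A(a)$. Write $t=\zeta\bar\zeta$ with $\zeta\in L[x_v]$, and replace $x_w$ by $x_w\zeta$ whenever $v\cdot w=1$. We have $\zeta x_w=x_w\bar\zeta$ for these $w$, and $\zeta$ commutes with the other $x_w$. So the result is a frame with function $a\,t^v$. In particular, moves preserve $\mathcal X_V(L)$.

Let $y_v$ denote $v$ regarded as an element of $\operatorname{Sym}(V)$. For $v\ne0$, define the Demazure operator $D_vf=(f+\tau_vf)/y_v$ on $\operatorname{Sym}(V)$.

**3.2. Lemma.** *Let $m\ge1$, $N=2^m$ and $0\ne w\in V$. There are nonzero $v_1,\dots,v_N\in V$ with $D_{v_1}\cdots D_{v_N}(y_w^N)=1$.*

*Proof.* Regard $y_v$ as the linear form $\xi\mapsto v\cdot\xi$ on $V$. Let $\mathfrak a$ be the ideal of polynomials whose restriction to every Lagrangian $U\subset V$ is zero in $\operatorname{Sym}(U^*)$. If $v\cdot w=1$, then $D_v(y_w^N)=y_v^{N-1}\notin\mathfrak a$. It therefore suffices to show that if $f\notin\mathfrak a$ is homogeneous with $0<\deg f<N$, then $D_vf\notin\mathfrak a$ for some $v$.

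Suppose not. Then $f$ is $\operatorname{Sp}(V)$-invariant modulo $\mathfrak a$. Choose $U$ with $f|_U\ne0$. The stabiliser of $U$ maps onto $\operatorname{GL}(U)$, so $f|_U$ is $\operatorname{GL}(U)$-invariant.

For $v\in U$ we have $y_v|_U=0$, so $(D_vf)|_U$ is the derivative of $f|_U$ in the direction $v$. All these derivatives vanish. Hence $f|_U$ is the square of a $\operatorname{GL}(U)$-invariant of positive degree less than $2^{m-1}$. This contradicts Dickson's theorem [Di] that the invariants of $\operatorname{GL}_m(\mathbb F_2)$ are generated in degrees $2^m-2^j$, $0\le j<m$. ∎

**3.3. Theorem.** *Let $m\ge1$, and suppose that every finite extension of $F$ has 2-power degree. Then any $a\in\mathcal X_V(F)$ can be transformed by fewer than $2^m$ moves into a function taking the value $1$ at a nonzero vector.*

*Proof.* Suppose that this fails for $a$. Identify $A(a)$ with $M_N(F)$, where $N=2^m$, and take $w,v_1,\dots,v_N$ as in Lemma 3.2. We construct smooth varieties $Y_j$ of dimension $j$, each with a family of frames
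$$M_N(\mathcal O_{Y_j})=\bigoplus_{v\in V}\mathcal L_v^{(j)},$$
where the $\mathcal L_v^{(j)}$ are line bundles.

Start with the given frame on $Y_0=\operatorname{Spec}F$. Let $\pi:P_j\to Y_{j-1}$ be the bundle of lines in the quadratic algebra $\mathcal O\oplus\mathcal L^{(j-1)}_{v_j}$. Let $Z_j\subset P_j$ be the zero locus of the norm form, and put $Y_j=P_j\setminus Z_j$. On $Y_j$ the tautological bundle $\mathcal O(-1)$ is locally generated by a unit $\zeta$. The construction of 3.1 gives a new family of frames, in which $\mathcal L_v^{(j)}$ is isomorphic to $\pi^*\mathcal L_v^{(j-1)}$ if $v\cdot v_j=0$, and to $\pi^*\mathcal L_v^{(j-1)}\otimes\mathcal O(-1)$ otherwise.

The frame at an $F$-point of $Y_{j-1}$ arises from the given one by $j-1$ moves, so its value at $v_j$ is not a square. Thus $Z_j(F)=\emptyset$, and all closed points of $Z_j$ have even degree. It follows by induction that the degree of zero-cycles induces a homomorphism
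$$\deg_j:\operatorname{CH}_0(Y_j)\to\mathbb Z/2\mathbb Z.$$
Indeed, it is defined on $\operatorname{CH}_0(P_j)$ by proper pushforward, and it vanishes on the image of $\operatorname{CH}_0(Z_j)$.

The map $v\mapsto c_1(\mathcal L_v^{(j)})$ is additive, so it extends to a ring homomorphism $\varphi_j:\operatorname{Sym}(V)\to\operatorname{CH}^*(Y_j)/2$. Put $h=c_1(\mathcal O(-1))$ and $y=\varphi_{j-1}(y_{v_j})$. Modulo 2 we have $h^2=hy$ on $P_j$, so $\pi_*1=0$ and $\pi_*h^i=y^{i-1}$ for $i\ge1$. Since $\varphi_j(y_v)=\varphi_{j-1}(y_v)+(v\cdot v_j)h$, this gives
$$\deg_j\varphi_j(f)=\deg_{j-1}\varphi_{j-1}(D_{v_j}f)$$
for every homogeneous $f$ of degree $j$. By Lemma 3.2, $\deg_N c_1(\mathcal L_w^{(N)})^N=1$.

On the other hand, $\mathcal L_w^{(N)}$ is locally generated by an invertible matrix, so its action gives an isomorphism $\mathcal L_w^{(N)}\otimes\mathcal O^{N}\simeq\mathcal O^N$. Taking top Chern classes gives $c_1(\mathcal L_w^{(N)})^N=0$, a contradiction. ∎

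Every field of characteristic not 2 has an extension as in the theorem that is a union of finite extensions of odd degree. Theorem C follows.

## 4. Detection and symbols

**4.1. Flats.** Let $Q=Q(V)$ be the set of quadratic forms $\theta:V\to\mathbb F_2$ with polar form $v\cdot w$ and Arf invariant zero. It has $c_m=2^{m-1}(2^m+1)$ elements. Write $\theta+u$ for the form $w\mapsto\theta(w)+u\cdot w$. For $\theta\in Q$, we have $\theta+u\in Q$ if and only if $\theta(u)=0$.

A *$d$-flat* is a subset $\theta+W\subset Q$, where $W$ is a $d$-dimensional subspace on which $\theta$ vanishes. We call $W$ its *direction*. Every totally isotropic subspace is a direction, and every flat lies in an $m$-flat. Two distinct $d$-flats with the same direction have the form $\theta+W$ and $\theta+u+W$ with $u\in W^\perp$ and $\theta(u)=0$, so their union is a $(d+1)$-flat.

A choice of origin and basis $(\theta;v_1,\dots,v_d)$ determines a *generic point* of the flat:
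$$a=(-1)^\theta\,t_1^{v_1}\cdots t_d^{v_d}\in\mathcal X_V(k(t_1,\dots,t_d)).$$
The algebra $A(a)$ is split because $a$ is trivial on a Lagrangian. By 2.1(b), each $\alpha\in\operatorname{Inv}(\mathcal X_V)$ satisfies
$$\alpha(a)=\sum_S h_S\,(t_S),\qquad h_S\in H(k),\tag{1}$$
and this formula remains valid for arbitrary nonzero values of the $t_i$.

**4.2. Theorem.** *An invariant $\alpha\in\operatorname{Inv}(\mathcal X_V)$ that vanishes at all generic points of flats is zero.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. Fix $v\neq0$, choose $w$ with $v\cdot w=1$, and put $V'=\{v,w\}^\perp$. The elements $a\in\mathcal X_V$ with $a(v)=1$ correspond to pairs $(t,a')$, where $t=a(w)$ and $a'=a|_{V'}\in\mathcal X_{V'}$. On these, $\alpha(a)=\alpha'(a')+(t)\alpha''(a')$.

If $a'$ is a generic point of a flat and $t$ is a new variable, then $a$ is also a generic point of a flat. So $\alpha'=\alpha''=0$ by induction. Thus $\alpha(a)=0$ whenever $a(v)=1$ for some $v\ne0$.

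By Lemma 2.3 applied to $t\mapsto\alpha(a\,t^v)$, the invariant $\alpha$ is unchanged by moves. Theorem 3.3 and 2.1(a) now give $\alpha=0$. ∎

**4.3. Linear functions.** An $\mathbb F_2$-valued function $f$ on the $d$-dimensional totally isotropic subspaces of $V$ is called *linear* if
$$f(W+\mathbb F_2v)+f(W+\mathbb F_2w)+f(W+\mathbb F_2(v+w))=0\tag{2}$$
whenever $W$ is totally isotropic of dimension $d-1$ and $v,w\in W^\perp$ are independent modulo $W$. We allow $v\cdot w=1$. For such $W,v,w$ there is always a $\theta\in Q$ vanishing on $W$, $v$ and $w$. Let $\Lambda_d(V)$ be the space of linear functions, and put $\Lambda(V)=\bigoplus_{d=0}^m\Lambda_d(V)$.

The *order* of a nonzero $\alpha\in\operatorname{Inv}(\mathcal X_V)$ is the largest $d$ for which the top coefficient $h_{\{1,\dots,d\}}$ in (1) is nonzero for some $(\theta;v_1,\dots,v_d)$. It exists by Theorem 4.2, because each $h_S$ is the top coefficient on a subflat.

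**4.4. Lemma.** *If $\alpha$ has order $d$, its top coefficient on a $d$-flat depends only on the direction. The resulting function, called the symbol of $\alpha$, is a nonzero element of $\Lambda_d(V)\otimes H(k)$.*

*Proof.* Changes of origin and basis in a flat are generated by the substitutions $t_i\mapsto -t_i$ and $t_i\mapsto t_it_j$, which preserve the top coefficient. To compare two parallel flats, put $t_{d+1}=\pm1$ in (1) for their union, whose top coefficient is zero.

For (2), choose $\theta$ vanishing on $W,v,w$, let $a_0$ be a generic point of $\theta+W$, and put $a(r,t)=a_0r^vt^w$. If $v\cdot w=0$, this is a generic point of a $(d+1)$-flat, and (2) follows on setting $r=t$.

If $v\cdot w=1$, then $a(r,t)\in\mathcal X_V$ whenever $(r)(t)=0$. Let $r$ be a new variable, and apply Lemma 2.3 with $c=r$ to $\beta(t)=\alpha(a(r,t))+\alpha(a(1,t))$. The equality $\beta(-r)=\beta(1)$ reads
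$$\alpha(a(r,-r))+\alpha(a(1,-r))+\alpha(a(r,1))=\alpha(a_0).$$
The three arguments on the left are generic points of flats with the three directions in (2). Compare the coefficients of $(t_1)\cdots(t_{d-1})(r)$. ∎

Functions on $Q$ have symbols too. Let $\mathcal P_d$ be the space of functions $g:Q\to\mathbb F_2$ whose restriction to every flat is a polynomial of degree at most $d$. Equivalently, $g$ sums to zero on every $(d+1)$-flat. Thus $\mathcal P_{-1}=0$, and $\mathcal P_m$ consists of all functions.

**4.5. Lemma.** *For $g\in\mathcal P_d$, let $\sigma_d(g)(W)$ be the sum of $g$ over a $d$-flat with direction $W$. This defines an injection $\sigma_d:\mathcal P_d/\mathcal P_{d-1}\to\Lambda_d(V)$.*

*Proof.* Parallel flats give the same sum because their union is a flat. For (2), use the three pairwise unions of $\theta+W$, $\theta+v+W$ and $\theta+w+W$. The kernel is $\mathcal P_{d-1}$ by definition. ∎

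**4.6. Invariants attached to functions.** Let $g\in\mathcal P_d$. On a flat, expand $g(\theta+\sum\xi_iv_i)=\sum_Sg_S\prod_{i\in S}\xi_i$. We write $\alpha=[g]_d$ if $\alpha$ is an invariant of degree $d$ whose value at every generic point of a flat is the homogenisation
$$\sum_Sg_S\,\rho^{d-|S|}(t_S).$$
It suffices to check this on $m$-flats, and Theorem 4.2 shows that $[g]_d$ is unique if it exists. Homogenisation respects products, because $(t)(t)=\rho\,(t)$. If $g\notin\mathcal P_{d-1}$, then $[g]_d$ has order $d$ and symbol $\sigma_d(g)\otimes1$.

For $\theta\in Q$, the rule $x_v\mapsto(-1)^{\theta(v)}x_v$ defines an involution $\iota_\theta$ of $A(a)$. It stabilises the quaternion factors given by a symplectic basis. It is orthogonal because $\theta$ has $2^{m-1}(2^m+1)$ zeros. By Becher's theorem it is adjoint to an $m$-Pfister form $\pi_\theta(a)$, and we put $\varepsilon_\theta(a)=e_m(\pi_\theta(a))$.

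**4.7. Proposition.** *We have $\varepsilon_\theta(a)=0$ if $a(v)=1$ for some $v$ with $\theta(v)=1$. Moreover, $[g]_m=\sum_{\theta\in Q} g(\theta)\varepsilon_\theta$ for every function $g$ on $Q$.*

*Proof.* If $x_v^2=1$ and $\theta(v)=1$, the idempotent $e=(1+x_v)/2$ satisfies $\iota_\theta(e)=1-e$. So $\pi_\theta(a)$ is hyperbolic.

Now let $a$ be the generic point given by $(\theta';v_1,\dots,v_m)$. If $\theta$ is not in this flat, then $\theta(v_i)=1$ for some $i$, so $\varepsilon_\theta(a)=0$.

Otherwise write $\theta=\theta'+\sum\lambda_iv_i$, and complete the $v_i$ to a symplectic basis with $\theta(w_i)=0$. The elements $x_{v_i},x_{w_i}$ are symmetric, with squares $1$ and $(-1)^{\lambda_i}t_i$. So the involution on the $i$-th factor is adjoint to $\langle1,(-1)^{\lambda_i}t_i\rangle$. Hence $\varepsilon_\theta(a)$ is the homogenisation of $\prod_i(\xi_i+\lambda_i+1)$, which is the indicator function of $\theta$. ∎

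## 5. Counting linear functions

**5.1. Residues.** For $v\ne0$ define $r_v:\Lambda_d(V)\to\Lambda_{d-1}(v^\perp/v)$ by $(r_vf)(W/v)=f(W)$, with $r_v=0$ in degree zero. For a set $\Phi$ of nonzero vectors, let $\Lambda(V,\Phi)$ be the common kernel of the $r_v$ with $v\in\Phi$.

If $r_vf=0$, then $f$ is $\tau_v$-invariant. Indeed, if $W\not\subset v^\perp$, then $W$, $\tau_vW$ and $(W\cap v^\perp)+\mathbb F_2v$ form a triple as in (2).

**5.2. Lemma.** *Let $m\ge1$, let $\theta_0$ be any quadratic form with polar form $v\cdot w$, and put $\Phi=\theta_0^{-1}(1)$. Then $\Lambda_d(V,\Phi)=0$ for $d>0$, unless $d=m$ and $\theta_0\in Q$. In that case it is spanned by the symbol of $\varepsilon_{\theta_0}$.*

*Proof.* A function $f\in\Lambda_d(V,\Phi)$ is supported on subspaces $W$ with $\theta_0|_W=0$. Let $W_0$ be a hyperplane of such a $W$. Then $u\mapsto f(W_0+\mathbb F_2u)$, extended by zero at the origin, is a linear form on $W_0^\perp/W_0$ that vanishes on all nonsingular vectors.

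If $d<m$, this quadratic space has dimension at least 4 and is spanned by its nonsingular vectors. So $f(W)=0$.

If $d=m$, then $\theta_0\in Q$, and $f$ agrees on the two maximal singular subspaces containing $W_0$. Any two maximal singular subspaces are connected by such steps. So $f$ is a multiple of their indicator function, which is the symbol of $\varepsilon_{\theta_0}$. ∎

Let $A_j$ be the path with $j$ vertices. For $j\ge3$, let $E_j$ be the graph on $\{1,\dots,j\}$ with those of the edges $12,24,34,45,56,67,\dots$ that lie in this set. Thus $E_3=A_2\sqcup A_1$ and $E_4=A_4$. Define the power series
$$P(m,A_j)=(1+X)^{2m-j}\,\frac{1-X^{j+2}}{1-X^3},\qquad P(m,E_j)=(1+X)^{2m-j}(1+X^{j-1}).$$
The two definitions agree for $A_4=E_4$. With $j^-=\max(j-1,0)$, direct calculation gives
$$P(m,A_j)=P(m,A_{j+1})+X\,P(m-1,A_{j^-}).\tag{3}$$

**5.3. Proposition.** *We have $\dim\Lambda(V)=|Q|$. For $d<m$, the dimension of $\Lambda_d(V)$ is the coefficient of $X^d$ in $P(m,A_0)$.*

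*Proof.* For a graph $\Gamma$, a *$\Gamma$-system* is a linearly independent family in $V$ whose Gram matrix is the adjacency matrix of $\Gamma$. By Witt's theorem, all $\Gamma$-systems are conjugate under $\operatorname{Sp}(V)$. We write $\Lambda(m,\Gamma)$ for the space $\Lambda(V,\Phi)$ attached to any one of them.

Let $\nu(m,j)$ be the number of $\theta\in Q$ that take the value 1 on all vectors of an $E_j$-system. Then
$$\nu(m,3)=4^{m-2},\qquad\nu(m,4)=4^{m-2}-c_{m-2},$$
$$\nu(m,j)=\nu(m,j+1)+\nu(m-1,j-1)\qquad(4\le j<2m).$$
For the first formula, translation by the isolated vertex changes the Arf invariant. For the second, $\theta$ has Arf invariant 1 on the span of an $A_4$-system. For the third, separate the forms by their value at the next vertex $v$. Those with $\theta(v)=0$ map to $Q(v^\perp/v)$, and each element of that set has exactly one lift with value 1 at the vertex $j$.

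Consider the following table.

| $\Gamma$ | $\Gamma^+$ | $\Gamma^-$ | $B(m,\Gamma)$ |
|---|---|---|---|
| $A_0$ | $A_1$ | $A_0$ | $c_m$ |
| $A_1$ | $A_2$ | $A_0$ | $4^{m-1}+c_{m-1}$ |
| $A_2$ | $A_3$ | $A_1$ | $4^{m-1}$ |
| $A_3$ | $E_4$ | $A_2$ | $3\cdot4^{m-2}-c_{m-2}$ |
| $E_3$ | $E_4$ | $A_1$ | $3\cdot 4^{m-2}$ |
| $E_j$, $j\ge4$ | $E_{j+1}$ | $E_{j-1}$ | $2^{2m-j}+\nu(m,j)$ |

Suppose that $|\Gamma|<2m$. Using $c_m=4^{m-1}+2c_{m-1}$, one checks in each row that
$$\begin{aligned}B(m,\Gamma)&=B(m,\Gamma^+)+B(m-1,\Gamma^-),\\ P(m,\Gamma)&=P(m,\Gamma^+)+X\,P(m-1,\Gamma^-).\end{aligned}\tag{4}$$
The graph $\Gamma^+$ is an induced subgraph of $A_{2m}$ or $E_{2m}$, whose adjacency matrices are invertible modulo 2. So a $\Gamma$-system extends by a vector $v$ to a $\Gamma^+$-system. The old vectors orthogonal to $v$ form a $\Gamma^-$-system in $v^\perp/v$. We obtain an exact sequence
$$0\to\Lambda_d(m,\Gamma^+)\to\Lambda_d(m,\Gamma)\xrightarrow{\ r_v\ }\Lambda_{d-1}(m-1,\Gamma^-).\tag{5}$$

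Suppose instead that $|\Gamma|=2m>0$, so that $\Gamma$ is $A_2$ or $E_{2m}$. Let $\theta_0$ be the quadratic form with value 1 on the system. The group generated by the transvections of the system is transitive on $\theta_0^{-1}(1)$. For $A_2$ and $A_4$, this set consists of the 3, respectively 10, roots modulo 2. For any basis whose graph is a tree containing $E_6$, transitivity is a theorem of Janssen and of Brown and Humphries ([Ja, Theorem 3.8], [BH, Theorem 4.1]; see also [Se, §3]).

By 5.1 and Lemma 5.2, the Poincaré polynomial of $\Lambda(m,\Gamma)$ is then $1+X^m$ if $\theta_0\in Q$, and $1$ otherwise. Its value at 1 is $B(m,\Gamma)$, and it is congruent to $P(m,\Gamma)$ modulo $X^m$. These last two assertions also hold for $m=0$.

Starting from these terminal polynomials, define $\ell(m,\Gamma)=\ell(m,\Gamma^+)+X\ell(m-1,\Gamma^-)$. By (5), $\ell(m,A_0)$ bounds the Poincaré polynomial of $\Lambda(V)$ coefficientwise. By (4), its value at 1 is $c_m$, and it is congruent to $P(m,A_0)$ modulo $X^m$. But $\dim\Lambda(V)\ge c_m$ by Lemma 4.5. So the bound is attained in every degree. ∎

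# Part II: Classifying cohomological invariants

For odd $n$, we identify diagonal forms with frames and determine the possible symbols of invariants of $I^3_n$. The case of even $n$ then becomes a small system of linear equations over $H(k)$. Finally we compare $I^3_n$ with $\mathbf{Spin}_n$.

## 6. Invariants of $I^3_n$ for odd $n$

**6.1. Diagonal forms and signatures.** Let $n=2m+1$ with $m\ge0$. Let $V_m$ be the space of even subsets of $\{1,\dots,n\}$, with $v\cdot w=|v\cap w|$ modulo 2. For $q=\langle a_1,\dots,a_n\rangle$, the monomials form a frame of the even Clifford algebra $C_0(q)$, with
$$a(v)=(-1)^{|v|/2}\prod_{i\in v}a_i.$$
We have $q\in I^3_n$ if and only if $\det q=(-1)^{m+1}$ and $C_0(q)$ is split. The function $a$ and the determinant together determine the square classes $a_i$. So $\mathcal X_{V_m}$ is the functor of diagonal forms in $I^3_n$, and $\operatorname{Inv}(I^3_n)\subset\operatorname{Inv}(\mathcal X_{V_m})$.

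Taking $a_i=(-1)^{z_i}$ over $\mathbb R$ identifies $Q(V_m)$ with the set of $z\in\mathbb F_2^n$ for which
$$s(z)=\tfrac18\Big(1+\sum_i(-1)^{z_i}\Big)$$
is an integer. Translation by $v$ becomes ordinary addition. The values of $s$ are the first $N(n)$ terms of the sequence $0,1,-1,2,-2,\dots$, where we put $N(1)=1$.

Define functions $\mathbb Z\to\mathbb F_2$ by
$$p_i(s)=\binom{s+\lceil i/2\rceil-1}{i}.$$
The function $p_i$ vanishes at the first $i$ terms of the sequence and equals 1 at the next. Regarded as functions on $Q$, the $p_i$ with $i<N(n)$ therefore form a basis of the symmetric functions, and the other $p_i$ are zero. Pascal's rule gives, for $j\ge1$,
$$p_{2j-1}(-s)=p_{2j-1}(s),\qquad p_{2j}(-s)=p_{2j}(s)+p_{2j-1}(s).\tag{6}$$

**6.2. Lemma.** *Put $d(i)=\min(3i,m)$. Then $p_i\in\mathcal P_{d(i)}$, and $b_i=[p_i]_{d(i)}$ exists and belongs to $\operatorname{Inv}(I^3_n)$.*

*Proof.* At a generic point of a flat, the entries of $q$ are signed monomials in the $t_l$. Regard $\langle1\rangle\perp q$ as an element of the integral group ring of the group generated by the square classes $t_l$, with $\langle-u\rangle=-\langle u\rangle$. Evaluation at $t_l=(-1)^{\xi_l}$ sends it to $8s$.

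Expand this element as $\sum_Sn_S\prod_{l\in S}\langle\!\langle t_l\rangle\!\rangle$. Since its values are divisible by 8, so are the integers $2^{|S|}n_S$. Using
$$2=\langle\!\langle-1\rangle\!\rangle,\qquad\langle\!\langle u,u'\rangle\!\rangle=\langle\!\langle u\rangle\!\rangle+\langle\!\langle u'\rangle\!\rangle-\langle\!\langle uu'\rangle\!\rangle,$$
we can rewrite it as an integral combination $\sum_j n_j\phi_j$ of 3-Pfister forms whose slots are signed monomials.

Each $\phi_j$ evaluates to $8\chi_j$, where $\chi_j$ takes values in $\{0,1\}$ and is, modulo 2, a product of three affine functions. Its homogenisation in degree 3 is $e_3(\phi_j)$. Compare
$$\sum_i\binom si X^i=\prod_j(1+\chi_jX)^{n_j}\quad\text{and}\quad\gamma(\langle1\rangle\perp q)=\prod_j(1+e_3(\phi_j)X)^{n_j}.$$
This shows that $\binom si\in\mathcal P_{3i}$ and that $[\binom si]_{3i}(q)=\gamma_i(\langle1\rangle\perp q)$. By Vandermonde's identity, $p_i\in\mathcal P_{3i}$ and
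$$[p_i]_{3i}(q)=\sum_{j\le i}\binom{\lceil i/2\rceil-1}{i-j}\rho^{3(i-j)}\gamma_j(\langle1\rangle\perp q).$$
This is the invariant $g_3^i$ of [Gr], and it settles the case $3i<m$.

If $3i\ge m$, then $b_i=\sum_\theta p_i(s(\theta))\varepsilon_\theta$ by Proposition 4.7. It remains to verify the condition of Lemma 2.4. Let $v$ be a two-element subset. On the locus $a(v)=1$, write $b_i=\alpha'+(t)\alpha''$ as in the proof of Theorem 4.2. On a flat whose direction contains $v$, translation by $v$ interchanges two opposite signs, so it preserves $s$. Hence $\alpha''$ vanishes at all generic points of flats, and $\alpha''=0$ by Theorem 4.2. ∎

For $0\le j\le2m$, let $\Lambda(m,j)=\Lambda(V_m,\Phi)$ with $\Phi=\{\{1,2\},\dots,\{j,j+1\}\}$.

**6.3. Proposition.** *The elements $\sigma_{d(i)}(p_i)$, $0\le i<N(n)$, form a basis of $\Lambda(m,2m)$.*

*Proof.* Let $G_m(m,j)$ be the space of all functions on $Q$ that are symmetric in $z_1,\dots,z_{j+1}$. For $d<m$, let $G_d(m,j)$ be the span of the products $f(z)p_i(s)$, where $f$ is a polynomial symmetric in $z_1,\dots,z_{j+1}$ and $\deg f+3i\le d$.

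Then $G_d(m,j)\subset\mathcal P_d$. Any function in $\mathcal P_d$ with this symmetry has its symbol in $\Lambda_d(m,j)$, because on a flat whose direction contains a two-element subset, translation by that subset is a transposition. Along with the proposition, we prove the following by induction on $m$:

1. $\dim\Lambda(m,j)=\dim G_m(m,j)$.
2. For $d<m$, $\dim\Lambda_d(m,j)$ is the coefficient of $X^d$ in $P(m,A_j)$.
3. $\sigma_d(G_d(m,j))=\Lambda_d(m,j)$ for all $d\le m$.

The case $m=0$ is trivial. Let $j<2m$ and $v=\{j+1,j+2\}$. Deleting these two coordinates identifies $v^\perp/v$ with $V_{m-1}$. For $z'\in Q(V_{m-1})$, let $z'_{01}$ and $z'_{10}$ be obtained by inserting $01$ and $10$ in those positions. This does not change $s$. Put
$$\Delta g(z')=g(z'_{01})+g(z'_{10}),$$
so that $r_v\sigma_d(g)=\sigma_{d-1}(\Delta g)$.

We claim that, for $1\le d\le m$, every $g'\in G_{d-1}(m-1,j^-)$ lies in $\Delta G_d(m,j)$. Choose a function $\tilde g$ that is symmetric in $z_1,\dots,z_{j+1}$ and satisfies $\tilde g(z'_{01})=g'(z')$. For $d=m$, this is possible because $g'$ is symmetric in $z_1,\dots,z_j$. For $d<m$, replace each elementary symmetric polynomial in $z_1,\dots,z_j$ by the corresponding one in $z_1,\dots,z_{j+1}$, which preserves degrees. Then $g=z_{j+2}\tilde g$ lies in $G_d(m,j)$, and $\Delta g=g'$.

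Together with statement 3 for $m-1$, the claim gives exact sequences
$$0\to\Lambda_d(m,j+1)\to\Lambda_d(m,j)\xrightarrow{\ r_v\ }\Lambda_{d-1}(m-1,j^-)\to0,\tag{7}$$
$$0\to G_m(m,j+1)\to G_m(m,j)\xrightarrow{\ \Delta\ }G_{m-1}(m-1,j^-)\to0.$$
Statements 1 and 2 hold for $j=0$ by Proposition 5.3. These sequences and (3) give them for all $j$.

In particular, $\Lambda(m,2m)$ has dimension $N(n)$. For $d<m$, its component of degree $d$ has dimension 1 if $3\mid d$, and is zero otherwise.

Put $G=G_m(m,2m)$. The injections $(G\cap\mathcal P_d)/(G\cap\mathcal P_{d-1})\to\Lambda_d(m,2m)$ must all be bijective, since the total dimensions agree. For $d<m$, the space $G\cap\mathcal P_d$ thus has dimension $\lfloor d/3\rfloor+1$, so $p_0,\dots,p_{\lfloor d/3\rfloor}$ is a basis of it. This proves the proposition, and statement 3 for $j=2m$.

Statement 3 for smaller $j$ follows by descending induction from (7) and the claim, since $G_d(m,j+1)\subset G_d(m,j)$. ∎

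**6.4. Theorem.** *For odd $n$, the invariants $b_i$, $0\le i<N(n)$, form an $H(k)$-basis of $\operatorname{Inv}(I^3_n)$.*

*Proof.* Let $\alpha\in\operatorname{Inv}(I^3_n)$ have order $d$. By Lemmas 2.4 and 4.4, its symbol lies in $\Lambda_d(m,2m)\otimes H(k)$. By Proposition 6.3, subtracting a combination of the $b_i$ with $d(i)=d$ leaves either zero or an invariant of smaller order. So the $b_i$ generate. They are independent because their symbols of each order are independent. ∎

## 7. Invariants of $I^3_n$ for even $n$

Let $n=2m+2$ with $m\ge1$. Every form in $I^3_n$ can be written as $q=\langle t\rangle(\langle1\rangle\perp q')$ with $q'\in I^3_{2m+1}$. So every invariant has a unique expression
$$\alpha(q)=\alpha_0(q')+(t)\alpha_1(q'),\qquad\alpha_0,\alpha_1\in\operatorname{Inv}(I^3_{2m+1}).\tag{8}$$
Define $R_0,R_1:\operatorname{Inv}(I^3_{2m+1})\to\operatorname{Inv}(I^3_{2m-1})$ by
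$$\beta(\langle-1,u\rangle\perp\langle u\rangle q'')=R_0\beta(q'')+(u)R_1\beta(q'').$$
We write $b_i,d(i)$ for the data of Lemma 6.2 in dimension $2m+1$, and $b_i',d'(i)$ for those in dimension $2m-1$. Thus $b'_i=0$ for $i\ge N(2m-1)$.

**7.1. Lemma.** *A pair $(\alpha_0,\alpha_1)$ defines an invariant of $I^3_n$ by (8) if and only if $R_1\alpha_1=0$ and $R_1\alpha_0=R_0\alpha_1$. Moreover, $R_1b_0=R_1b_{2j-1}=0$, and*
$$R_0b_i=\rho^{d(i)-d'(i)}b_i',\qquad R_1b_{2j}=\rho^{d(2j)-1-d'(2j-1)}b'_{2j-1}.$$

*Proof.* Formula (8) always defines an invariant of diagonal forms. In Lemma 2.4, only pairs involving the first entry impose a condition. The condition is that the value at $\langle t,-t\rangle\perp\langle u\rangle(\langle1\rangle\perp q'')$ be independent of $t$. This value is
$$R_0\alpha_0+(tu)R_1\alpha_0+(t)R_0\alpha_1+(t)(tu)R_1\alpha_1,$$
evaluated at $q''$. The coefficients of $(t)(u)$ and $(t)$ give the stated equations.

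If $q''$ is a generic point of a flat and $u$ is a new variable, then $\langle-1,u\rangle\perp\langle u\rangle q''$ is also a generic point of a flat. Let $\xi$ be the coordinate corresponding to $u$, and let $s$ be the signature function in dimension $2m-1$. On this flat, $p_i$ restricts to $p_i(s)+\xi\,(p_i(s)+p_i(-s))$. The formulas follow from (6) and Theorem 4.2. ∎

**7.2. Theorem.** *Theorem A holds for even $n$. If $n=12j$ or $n=12j+2$, the summand isomorphic to $J_1(k)$ consists of the invariants $q\mapsto h\,(t)\,b_{2j}(q')$ with $h\in J_1(k)$.*

*Proof.* Put $M=\lfloor n/8\rfloor$. The equations of Lemma 7.1 separate according to the blocks of indices $\{0\}$ and $\{2j-1,2j\}$, for $1\le j\le M$. The first block gives exactly the constant invariants. For the others, write
$$\alpha_0=Ab_{2j-1}+Bb_{2j},\qquad\alpha_1=A'b_{2j-1}+B'b_{2j},$$
and put $\delta=d(2j)-1-d'(2j-1)$. Assume first that $b'_{2j}\ne0$. Then the equations are
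$$\rho^\delta B'=0,\qquad\rho^{d(2j)-d'(2j)}B'=0,\qquad\rho^\delta B=\rho^{d(2j-1)-d'(2j-1)}A'.$$
There are three cases.

(i) Suppose $m>6j$. Then $B'=0$ and $A'=\rho^2B$. We get free generators of degrees $6j-3$ and $6j$.

(ii) Suppose $m=6j-2$, $6j-1$ or $6j$, so that $\delta=0$, $1$ or $2$ respectively. Then $A'=\rho^\delta B$, and we get free generators of degrees $6j-3$ and $m$. In addition, $B'=0$ if $\delta=0$, while $B'$ ranges over $J_1(k)$ if $\delta>0$.

(iii) Suppose $m\le6j-3$. Then $B'=0$ and $B=\rho A'$. We get free generators of degrees $m$ and $m+1$.

The assumption $b'_{2j}\ne0$ fails only when $j=M$ and $m$ is $4M$ or $4M-1$. If $m=4M$, only the second equation disappears. Here $\delta=0$, so that equation was redundant. If $m=4M-1$, then $b_{2M}=0$ and $b'_{2M-1}=0$. So $A$ and $A'$ are unconstrained, and they give the same degrees as in (iii). ∎

## 8. Invariants of $\mathbf{Spin}_n$

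**8.1. The residue map.** Let $\boldsymbol\mu_2$ be the kernel of $\mathbf{Spin}_n\to\mathbf O^+_n$. The map $H^1(L,\mathbf{Spin}_n)\to I^3_n(L)$, $\eta\mapsto q_\eta$, is surjective, and its fibres are the orbits of $H^1(L,\boldsymbol\mu_2)$. By 2.1(b), each $\alpha\in\operatorname{Inv}(\mathbf{Spin}_n)$ satisfies
$$\alpha(\lambda\cdot\eta)=\alpha(\eta)+(\lambda)\,\partial\alpha(\eta)$$
for a unique invariant $\partial\alpha$. Since $(\lambda)$ is additive in $\lambda$, the invariant $\partial\alpha$ is constant on orbits. As in [Ri], we obtain an exact sequence
$$0\to\operatorname{Inv}(I^3_n)\to\operatorname{Inv}(\mathbf{Spin}_n)\xrightarrow{\ \partial\ }\operatorname{Inv}(I^3_n).\tag{9}$$

**8.2. Lemma.** *If $q\in I^3_n(F)$ has a subform $q_1$ with $\dim q_1\equiv2\pmod4$ and trivial signed discriminant, then $\partial\alpha(q)=0$ for all $\alpha$.*

*Proof.* The centre of $\mathbf{Spin}(q_1)$ contains a copy of $\boldsymbol\mu_4$ that contains the kernel $\boldsymbol\mu_2$. Choose $\eta$ with $q_\eta=q$. Twisting by $\eta$ gives maps
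$$H^1(L,\boldsymbol\mu_4)\to H^1(L,\mathbf{Spin}(q))\simeq H^1(L,\mathbf{Spin}_n),$$
natural in $L/F$, which send the class of $\lambda^2$ to $\lambda\cdot\eta$. Composing with $\alpha$ gives an invariant of $\boldsymbol\mu_4$. By 2.1(b) it takes equal values at $\lambda^2$ and $1$. So $(\lambda)\partial\alpha(q)=0$ for an indeterminate $\lambda$, and the result follows. ∎

**8.3. Spinor forms.** The canonical involution of the even Clifford algebra in 6.1 corresponds to the quadratic form $\theta_0(v)=|v|/2$ on $V_m$. This form lies in $Q$ exactly when $2m+1\equiv\pm1\pmod8$. In that case we write $\varepsilon=\varepsilon_{\theta_0}$.

Let $n\equiv\pm1\pmod8$. The spin representation preserves a quadratic form. Twisting it by $\eta$ gives a form $S_\eta$ whose adjoint involution is the canonical involution of $C_0(q_\eta)$. Hence $S_\eta\simeq\langle c\rangle\pi_\eta$ for an $m$-Pfister form $\pi_\eta$ with $e_m(\pi_\eta)=\varepsilon(q_\eta)$. Put
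$$\omega(\eta)=(c)\,e_m(\pi_\eta).$$
This is well defined, because $(u)e_m(\pi_\eta)=0$ for every similarity factor $u$ of $\pi_\eta$. Since $S_{\lambda\cdot\eta}\simeq\langle\lambda\rangle S_\eta$, we have $\partial\omega=\varepsilon$.

Let $n\equiv0\pmod8$, and write $q_\eta=\langle t\rangle(\langle1\rangle\perp q')$. Each simple component of $C_0(q_\eta)$ is isomorphic to $C_0(q')$ as an algebra with involution. So a fixed half-spin representation defines $S_\eta$, $\pi_\eta$ and $\omega$ in the same way.

For anisotropic vectors $x,x'$ of $q_\eta$, the Clifford product $xx'$ acts on $S_\eta$ as a similitude with multiplier $q_\eta(x)q_\eta(x')$. Therefore $\omega'(\eta)=(t)\,\omega(\eta)$ does not depend on the choice of $t$. In the notation of (8),
$$\partial\omega(q)=\varepsilon(q'),\qquad\partial\omega'(q)=(t)\,\varepsilon(q').$$

**8.4. Theorem.** *$\operatorname{Inv}(\mathbf{Spin}_n)$ is the direct sum of $\operatorname{Inv}(I^3_n)$ and the free module with basis $\{\omega\}$ if $n\equiv\pm1\pmod8$, or with basis $\{\omega,\omega'\}$ if $n\equiv0\pmod8$. For all other $n\ge3$, it equals $\operatorname{Inv}(I^3_n)$.*

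*Proof.* Suppose that $\beta\in\operatorname{Inv}(\mathcal X_{V_m})$ vanishes whenever $a(v)=1$ for some $v$ with $\theta_0(v)=1$. We claim that $\beta\in H(k)\varepsilon$ if $\theta_0\in Q$, and that $\beta=0$ otherwise.

If $\beta\neq0$, its symbol is killed by all $r_v$ with $\theta_0(v)=1$. By Lemma 5.2, either $\beta$ has order 0, or $\theta_0\in Q$ and the symbol of $\beta$ is a multiple of that of $\varepsilon$. In the second case subtract this multiple of $\varepsilon$, which preserves the hypothesis by Proposition 4.7. What remains is constant. It vanishes at some point, so it is zero. This proves the claim.

Now $a(v)$ is the signed discriminant of the subform indexed by $v$, and $\theta_0(v)=1$ means that $|v|\equiv2\pmod4$. By Lemma 8.2, the claim applies to $\partial\alpha$ when $n$ is odd, and to both components of $\partial\alpha$ in (8) when $n$ is even. If $n\equiv2\pmod4$, Lemma 8.2 with $q_1=q$ gives $\partial\alpha=0$ directly.

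So the image of $\partial$ is zero unless $n\equiv0,\pm1\pmod8$, and in those cases it is spanned by the residues computed in 8.3. These residues are $H(k)$-linearly independent, by Proposition 4.7 and the uniqueness in (8). The theorem follows from (9). ∎

**8.5. The classification in small dimensions.** The table lists the degrees given by Theorems A and B. There are no restrictions on $k$ beyond $\operatorname{char}k\ne2$. The rows with $n\le12$ and $n=14$ agree with [Ga] and [Ri] under the hypotheses made there.

| $n$ | Free generators of $\operatorname{Inv}(I^3_n)$ | Copy of $J_1(k)$ | Further free generators for $\mathbf{Spin}_n$ |
|---|---|---|---|
| 7 | 0, 3 | | 4 |
| 8 | 0, 3, 4 | | 4, 5 |
| 9 | 0, 3, 4 | | 5 |
| 10 | 0, 3, 4 | | |
| 11 | 0, 3, 5 | | |
| 12 | 0, 3, 5 | 6 | |
| 13 | 0, 3, 6 | | |
| 14 | 0, 3, 6 | 7 | |
| 15 | 0, 3, 6, 7 | | 8 |
| 16 | 0, 3, 6, 7, 8 | | 8, 9 |
| 17 | 0, 3, 6, 8, 8 | | 9 |
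| 18 | 0, 3, 6, 8, 9 | | |
| 24 | 0, 3, 6, 9, 11, 11, 12 | 12 | 12, 13 |

## References

[Be] K. J. Becher, A proof of the Pfister Factor Conjecture, *Invent. Math.* 173 (2008).

[BB] A. Blokhuis and A. E. Brouwer, The universal embedding dimension of the binary symplectic dual polar space, *Discrete Math.* 264 (2003).

[BH] R. Brown and S. P. Humphries, Orbits under symplectic transvections II: the case $K=\mathbb F_2$, *Proc. London Math. Soc.* 52 (1986).

[De] M. Demazure, Désingularisation des variétés de Schubert généralisées, *Ann. Sci. École Norm. Sup.* 7 (1974).

[Di] L. E. Dickson, A fundamental system of invariants of the general modular linear group with a solution of the form problem, *Trans. Amer. Math. Soc.* 12 (1911).

[Ga] S. Garibaldi, *Cohomological invariants: exceptional groups and spin groups*, Mem. Amer. Math. Soc. 200 (2009).

[GMS] S. Garibaldi, A. Merkurjev and J.-P. Serre, *Cohomological invariants in Galois cohomology*, Amer. Math. Soc., 2003.

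[Gr] N. Garrel, Witt and cohomological invariants of Witt classes, *Ann. K-Theory* 5 (2020); arXiv:1712.01748.

[HW] C. Haesemeyer and C. Weibel, Norm varieties and the chain lemma (after Markus Rost), in *Algebraic Topology*, Abel Symp. 4, Springer, 2009.

[Ja] W. A. M. Janssen, Skew-symmetric vanishing lattices and their monodromy groups, *Math. Ann.* 266 (1983).

[KP] V. G. Kac and D. H. Peterson, Generalized invariants of groups generated by reflections, in *Geometry Today*, Birkhäuser, 1985.

[La] T. Y. Lam, *Introduction to quadratic forms over fields*, Amer. Math. Soc., 2005.

[Li] P. Li, On the universal embedding of the $Sp_{2n}(2)$ dual polar space, *J. Combin. Theory Ser. A* 94 (2001).

[Me] A. Merkurjev, Invariants of algebraic groups and retract rationality of classifying spaces, *Proc. Sympos. Pure Math.* 94 (2017).

[Ri] S. W. Rigby, Galois cohomology of algebraic groups acting on the tensor product of two composition algebras, arXiv:2112.09677.

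[Ro] M. Rost, On the Galois cohomology of Spin(14), preprint, 1999, revised 2006.

[Se] A. I. Seven, Orbits of groups generated by transvections over $\mathbb F_2$, arXiv:math/0303098.
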